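# The corner transfer matrix formulas for elliptic IRF models hold up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Andrews–Baxter–Forrester formula for the local height probabilities of the elliptic RSOS models in regime III, for every number of heights. We also prove the Barber–Baxter formula for the spontaneous magnetization of the eight-vertex model. Both results hold at all subcritical temperatures. We obtain in addition the free energy, exponential mixing, and, for isotropic weights, all periodic Gibbs measures. The main step is to show that the winding number of the transfer matrix is a quasi-local operator with integer spectrum. This forces the low-temperature series to continue analytically up to the critical point. We use neither the Bethe ansatz nor any analyticity hypothesis.

## 1. Introduction

Borodin [Bo] set out to carry exact formulas for height observables from vertex models to the interaction-round-a-face (IRF) models of the elliptic quantum group $E_{\tau,\eta}(sl_2)$. His probabilistic results require a trigonometric limit. In [Bo, §8] he singles out, and leaves aside, the elliptic case with $2\eta$ of finite order.

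For spin ½ and $2\eta=1/r$ these weights are, up to gauge, those of Andrews, Baxter and Forrester [ABF]. We determine the height distribution of the resulting equilibrium models. The same proof applies to the eight-vertex model.

### 1.1 The models

Let $\Gamma$ be the path $1,\dots,r-1$ with $r\ge4$, or the cycle $\mathbb Z/4$. A *height function* is a map $h:\mathbb Z^2\to\Gamma$ sending neighbours to neighbours. A face with heights $a,c$ at its NW and SE corners and $b,d$ at its SW and NE corners has weight $w_\zeta(a,c;b,d)$.

Fix $0<x<\zeta<1$ and $0<y<1$. With $(z;p)=\prod_{n\ge0}(1-zp^n)$, put
$$\xi=x/\zeta,\qquad p=x^2y^2,\qquad E(z)=(z;p)(p/z;p),\qquad \Theta(z)=(z;p^2)(p^2/z;p^2).$$

**RSOS model.** Here $\Gamma$ is the path, $y=x^{r-1}$, $\psi_a=E(x^{2a})$, and
$$\begin{aligned}
w_\zeta(a\pm1,a\mp1;a,a)&=\zeta E(\xi^2),\\
w_\zeta(a,a;a\pm1,a\mp1)&=\xi E(\zeta^2)\sqrt{\psi_{a-1}\psi_{a+1}}/\psi_a,\\
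w_\zeta(a,a;a\pm1,a\pm1)&=E(x^2)E(x^{2a}\zeta^{\pm2})/\psi_a .
\end{aligned}$$
This is regime III of [ABF] in conjugate-modulus form.

**Eight-vertex model.** Here $\Gamma=\mathbb Z/4$, $\psi_a=1$, and $\Theta(p)\,w_\zeta(a,c;b,d)$ equals
$$\begin{aligned}
\mathsf a&=\zeta\,\Theta(y^2)\Theta(\xi^2)\Theta(p\zeta^2)&&(a\ne c,\ b=d),\\
\mathsf b&=\xi\,\Theta(y^2)\Theta(p\xi^2)\Theta(\zeta^2)&&(a=c,\ b\ne d),\\
\mathsf c&=\Theta(x^2)\Theta(p\xi^2)\Theta(p\zeta^2)&&(a=c,\ b=d),\\
\mathsf d&=y\,\Theta(x^2)\Theta(\xi^2)\Theta(\zeta^2)&&(a\ne c,\ b\ne d).
\end{aligned}$$
This parametrizes the ordered phase $\mathsf c>\mathsf a+\mathsf b+\mathsf d$ [Ba2, Ch. 10]. Once the parity of $h$ is fixed, each site has two possible heights, which are the usual Ising spins. We assume $x\neq y$. The case $x=y$ is a pair of independent Ising models and is classical.

In both models $x=0$ is zero temperature, and criticality is approached as $x,y\to1$. The *ground states* $g=(b,c)$ are indexed by the set $\mathcal G$ of oriented edges of $\Gamma$: the height is $b$ on even sites and $c$ on odd sites.

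### 1.2 Results

Call a path $\sigma$ in $\Gamma$ *straight at $j$* if $\sigma_{j-1}\ne\sigma_{j+1}$. Let $H(\sigma)$ be the sum of all $j\geq 1$ at which $\sigma$ is straight. Define a probability distribution on $\Gamma$ by
$$P_g(a)\ \propto\ \psi_a\sum_{\sigma:\ \sigma_0=a}x^{2H(\sigma)},\tag{1}$$
where $\sigma=(\sigma_0,\sigma_1,\dots)$ runs over paths that eventually equal $b$ at even and $c$ at odd times. Define $\kappa=\kappa(\zeta)$ by
$$\log\kappa=-\sum_{m\ge1}\frac{(x^{2m}+y^{2m})(\zeta^{2m}+\xi^{2m})}{m(1-p^m)(1+x^{2m})}.$$

**Theorem.** For both models and all parameters as above, the following hold.

**(a)** The partition function of the $N\times N$ torus, $N$ even, is $\kappa^{N^2}(|\mathcal G|+o(1))$.

**(b)** There are distinct $2\mathbb Z^2$-invariant Gibbs measures $\mu_g$, $g\in\mathcal G$, with exponentially decaying correlations, such that $\mu_g(h_0=a)=P_g(a)$.

**(c)** Under any periodic Gibbs measure, the law of a row is a convex combination of its laws under the $\mu_g$. For isotropic weights ($\zeta=\xi$), every periodic Gibbs measure is itself a convex combination of the $\mu_g$.

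**(d)** In the RSOS model, if $g$ takes the value $1$ or $r-1$, the measures in growing boxes with boundary condition $g$ converge to $\mu_g$.

The sums (1) are known in closed form. For the eight-vertex model, the set of straight positions is an arbitrary finite set, and $\sigma_0=b$ exactly when it contains an even number of odd integers. By (b) and (c), the spontaneous magnetization, meaning the largest magnetization of a periodic Gibbs measure, is therefore
$$P_g(b)-P_g(b+2)=\prod_{n\ge1}\frac{1-x^{4n-2}}{1+x^{4n-2}}.\tag{2}$$

For the RSOS model put $\ell=\min(b,c)$. The combinatorial evaluation of the one-dimensional sums in [ABF, §2] gives, for $a\equiv b \pmod 2$,
$$P_g(a)\propto x^{a^2/r-a}\psi_a\;\mathsf k\Big(\frac ar,\frac{\ell}{r-1}\Big),\qquad
\mathsf k(u,v)=\sum_{j\in\mathbb Z}\Big(x^{r(r-1)(u-v+2j)^2}-x^{r(r-1)(u+v+2j)^2}\Big).\tag{3}$$

The critical exponents that were read off from these formulas thus become theorems. For (2) this is the continuously varying exponent $\pi/(16\bar\mu)$, where $\bar\mu=\pi\log x/\log(xy)$ [BB]. For (3), write $x=e^{-\varepsilon}$ and let $t=e^{-2\pi^2/(r\varepsilon)}$ be the temperature variable of [ABF]. Poisson summation gives
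$$P_g(a)\propto\Big(\sin\frac{\pi a}r+O(t)\Big)\sum_{j\ge1}t^{\frac{j^2-1}{8(r-1)}}\sin\frac{\pi ja}{r}\,\sin\frac{\pi j\ell}{r-1}.$$
These are Huse's multicritical exponents [Hu], associated with the unitary minimal models.

We will use one further consequence of the closed forms. The kernel $\mathsf k$ is a multiple of the Dirichlet heat kernel on $[0,1]$, so its ordered $2\times2$ minors are strictly positive [KM]. Hence, for fixed parity, $P_g$ is stochastically increasing in $\ell$, strictly so when $b$ is odd. Together with (2), this shows in both models that
$$\text{the pair }(P_{(b,c)},P_{(c,b)})\text{ determines }(b,c).\tag{4}$$

### 1.3 Previous work

Formula (2) was conjectured by Barber and Baxter in 1973 [BB]. Baxter derived it by his corner transfer matrix method [Ba1, Ba2], and [ABF] derived (3) in the same way. The formula for $\kappa$ is also due to these authors. The derivations assume that certain infinite matrices exist and are analytic and periodic in the spectral parameter. The vertex operator approach [JM] makes similar assumptions.

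To my knowledge, (2) and (3) had been proved only in free-fermion and degenerate cases.

- For $r=4$ and for $x=y$ they are the Onsager–Yang formula [Ya]. Critical properties near the Ising point were obtained perturbatively in [Ma].
- For the six-vertex model ($y=0$), the free energy and correlation length were established in [DGHMT], and the free energy more generally in [DKKMT].
- The one-point height law of the isotropic antiferroelectric six-vertex model was proved very recently in [6V].

The theorem covers the interacting elliptic models, for all $r$, anisotropies and subcritical temperatures. We do not treat regimes I, II and IV of [ABF]. For the intermediate RSOS ground states we construct the phases and prove (3), but we do not claim the boundary-condition statement (d).

### 1.4 Outline

Section 3 proves the inversion relation of Stroganov [St] and Baxter in operator norm, with an exponentially small error. A Hilbert–Schmidt version underlies the quasi-local charges of Ilievski, Medenjak and Prosen [IMP].

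Sections 4 and 5 construct the winding operator. Its spectrum is integral, so its gap cannot close. Quasi-adiabatic continuation [HW, BMNS] then needs only bounded times and is analytic in $x$.

Sections 6 and 7 prove (1) as an identity of formal power series and continue it analytically. Section 8 treats Gibbs measures.

## 2. Algebraic input

We let $x$ vary in $J=[0,x_*]$, where $x_*$ is the value of interest. We keep $y=x^{r-1}$ in the RSOS model and keep $y/x$ fixed in the eight-vertex model. Norms are $\ell^2$ operator norms. Constants do not depend on $N$ or $n$.

Let $X_j(\zeta)$ act on the span of paths by changing $\sigma_j$ to $\sigma_j'$ with amplitude $w_\zeta(\sigma_{j-1},\sigma_{j+1};\sigma_j,\sigma'_j)$. The classical Yang–Baxter and inversion identities [ABF, Ba2] are
$$X_j(\alpha)X_{j+1}(\alpha\beta)X_j(\beta)=X_{j+1}(\beta)X_j(\alpha\beta)X_{j+1}(\alpha),\tag{5}$$
$$X_j(\zeta)X_j(1/\zeta)=\rho(\zeta):=E(x^2\zeta^2)E(x^2\zeta^{-2}),\qquad X_j(1)=E(x^2).\tag{6}$$

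The following properties are read off from the weights.

**(W1)** The weight is symmetric under $a\leftrightarrow c$ and under $b\leftrightarrow d$. It satisfies the crossing relation
$$w_\zeta(a,c;b,d)=\sqrt{\psi_b\psi_d/\psi_a\psi_c}\;w_{x/\zeta}(b,d;a,c).$$

**(W2)** It is holomorphic for $x$ near $J$ and $\zeta\in\mathbb C^*$, and real for real arguments. At $x=0$, $X_j(\zeta)$ is diagonal, with entry $\zeta$ if the path is straight at $j$ and $1$ otherwise.

**(W3)** It is a convergent power series in $(\zeta,\xi)$. The constant term is $1$ if the face is *flat* ($a=c$ and $b=d$) and $0$ otherwise.

A *singlet at $j$* is a vector $\sum_b\sqrt{\psi_b}\,|\dots,a,b,a,\dots\rangle$, with $b$ in position $j$. Let $F_j$ be the orthogonal projection onto the complement of the singlets. By (W1) and (6), $X_j(x)F_j=0$.

**(W4)** If $0<y<x$, then $S_j:=X_j(1/x)$ is positive semidefinite and has the same range as $F_j$.

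To check (W4) in the RSOS model, note that the straight entry is $x^{-1}E(x^4)>0$. The block with $\sigma_{j\pm1}=a$, in the basis $a+1,a-1$, is
$$\frac{E(x^2)}{\psi_a}\begin{pmatrix}\psi_{a-1}&-\sqrt{\psi_{a-1}\psi_{a+1}}\\-\sqrt{\psi_{a-1}\psi_{a+1}}&\psi_{a+1}\end{pmatrix}.$$
For $a=1$ and $a=r-1$ the block is the $1\times1$ zero matrix.

In the eight-vertex model at $\zeta=1/x$ we have $\mathsf c=-\mathsf b=\Theta(x^2)\Theta(y^2)\Theta(y^2/x^2)>0$ and
$$\mathsf a=x^{-1}\Theta(x^4)\Theta(y^2)^2,\qquad \mathsf d=-yx^{-2}\Theta(x^4)\Theta(x^2)^2 .$$
The function $z^{-1}\Theta(z^2)/\Theta(pz^2)$, a multiple of Baxter's snh, is strictly decreasing on $(\sqrt p,1)$. Comparing its values at $y$ and $x$ gives $\mathsf a>|\mathsf d|$. This proves (W4).

For even $N$, the transfer matrix acts on closed paths of length $N$, called *rows*, by
$$T(\zeta)_{\sigma',\sigma}=\prod_{j\in\mathbb Z/N}w_\zeta(\sigma'_j,\sigma_{j+1};\sigma_j,\sigma'_{j+1}).$$
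By (5) and (6) these matrices commute. By (W1), $T(\zeta)^{\mathsf t}=T(x/\zeta)$. So for $x\in J$ they form a commuting normal family. At $x=0$,
$$T(\zeta)=\tau\,\zeta^{\mathcal N_0},\tag{7}$$
where $\tau$ is the shift and $\mathcal N_0$ counts straight positions.

## 3. The inversion relation in operator norm

Consider two rows of faces, the lower with parameter $\beta$ and the upper with parameter $x\beta$. Fix the bottom path $\sigma$ and the top path $\sigma'$. Column $j$ defines a matrix in the middle heights:
$$L_j(m',m)=w_\beta(m,\sigma_{j+1};\sigma_j,m')\,w_{x\beta}(\sigma'_j,m';m,\sigma'_{j+1}).$$
By crossing, the second factor equals
$$\sqrt{\psi_m\psi_{\sigma'_{j+1}}/\psi_{\sigma'_j}\psi_{m'}}\;w_{1/\beta}(m,\sigma'_{j+1};\sigma'_j,m'),$$
so $L_j$ is holomorphic at $x=0$ too.

Define the row vector $s_j(m)=\mathbf 1\{\sigma_j=\sigma'_j\}\sqrt{\psi_m/\psi_{\sigma_j}}$. Then (6) gives
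$$s_{j+1}L_j=\rho(\beta)\,\mathbf 1\{\sigma_{j+1}=\sigma'_{j+1}\}\,s_j.\tag{8}$$
Put $e_j=s_j^{\mathsf t}s_j/(s_js_j^{\mathsf t})$, with $e_j=0$ if $s_j=0$, and put $f_j=1-e_j$. By (8), $L_jf_j=f_{j+1}L_jf_j$.

Let
$$Y_j=X_j(x\beta)X_{j+1}(\beta),\qquad D_n(\beta)=Y_n\cdots Y_1F_1 .$$
The operator $D_n$ maps the path along the left and bottom sides of a strip of $n$ columns to the path along its top and right sides. Its entries are those of $L_n\cdots L_1f_1$. Since $Y_jF_j=F_{j+1}Y_jF_j$,
$$\|D_{n+n'}\|\le\|D_n\|\,\|D_{n'}\|.\tag{9}$$
Fixing the six heights at the two ends of the strip cuts $D_n$ into boundedly many blocks indexed by $(\sigma',\sigma)$. So $\|D_n\|$ is comparable to the largest norm of a block.

**Proposition 1.** There are $\theta<1$ and $C,\delta>0$ such that
$$\|D_n(\beta)\|\le C\theta^n|\rho(\beta)|^n$$
for all $n$, all $x$ in a complex neighbourhood of $J$, and $e^{-\delta}\le|\beta|\le e^\delta$.

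*Proof.* We have $\rho>0$ for $x\in J$ and $|\beta|=1$. By (9), continuity and compactness, it suffices to find, for each such $(x,\beta)$, one $n$ with $\|D_n\|<\rho^n$.

*Case $x=0$.* Here $L_j(m',m)=0$ unless $m'=\sigma_j=\sigma_j'$. If $L_2\neq0$, then $s_2$ has no zero entries. The range of $L_1f_1$ lies both in a coordinate line and in $\ker s_2$, so it is zero. Hence $D_2=0$.

*Case $0<y<x$.* First let $|\beta|=x^{-1/2}$. Then $Y_j^*=X_{j+1}(1/(x\beta))X_j(1/\beta)$. By (5),
$$Y_jS_j=S_{j+1}X_j(\beta)X_{j+1}(x\beta).$$
Therefore
$$Y_jS_jY_j^*=\rho(\beta)\rho(x\beta)S_{j+1}=|\rho(\beta)|^2S_{j+1}.$$
By (W4), $F_1\le CS_1$. Iterating gives $D_nD_n^*\le C|\rho|^{2n}S_{n+1}$, so $\|D_n\|\le C|\rho|^n$ on this circle.

Now exchange $\sigma\leftrightarrow\sigma'$ and $\beta\leftrightarrow1/\beta$. This fixes $f_1$. It multiplies $L_j$ by the scalar $\sqrt{\psi_{\sigma_{j+1}}\psi_{\sigma'_j}/\psi_{\sigma_j}\psi_{\sigma'_{j+1}}}$, and these scalars telescope. So the same bound holds on $|\beta|=x^{1/2}$.

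Between the two circles $\rho$ has no zeros. At $\beta=1$ we have $Y_jF_j=E(x^2)X_j(x)F_j=0$. Hence $D_n=(Y_nF_n)\cdots(Y_1F_1)$ vanishes there to order at least $n$.

Let $G$ be the Green function of this annulus. The function $\log\|D_n/\rho^n\|+nG(\cdot,1)$ is subharmonic and at most $\log C$ on the boundary. Thus
$$\|D_n(\beta)\|\le C|\rho(\beta)|^ne^{-nG(\beta,1)},$$
which suffices.

*Case $y>x>0$.* This occurs only in the eight-vertex model. Encode a path by its increments $\pm1$, so that $X_j$ acts on two adjacent copies of $\mathbb C^2$. The lower row is $V=X_n(\beta)\cdots X_1(\beta)$. By crossing and (6), the upper row is $\rho^nV^{-1}$.

So the entries of $\rho^{-n}L_n\cdots L_1$ are those of $V^{-1}MV$, where $M$ runs over the matrix units on the last tensor factor. Multiplication by $f_1$ subtracts the normalized partial trace $\mathrm{tr}_1$ over the first factor. Hence $\|D_n\|/|\rho|^n$ is comparable, uniformly in $n$, to the norm of the map
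$$M\mapsto(\mathrm{id}-1\otimes\mathrm{tr}_1)(V^{-1}MV).$$
This norm is unchanged if $V$ is rescaled or conjugated by a product of one-site unitaries.

Conjugating every second factor by the Pauli matrix $\sigma^y$ sends $(\mathsf a,\mathsf b,\mathsf c,\mathsf d)$ to $(\mathsf c,-\mathsf d,\mathsf a,-\mathsf b)$. Since $\Theta(p^2/z)=\Theta(z)=-z\Theta(1/z)$, these are $\beta$ times the weights with $(x,y,\beta)$ replaced by $(y,x,1/\beta)$. The previous case now applies. ∎

The entries of $T(x\beta)T(\beta)$ are $\mathrm{tr}(L_N\cdots L_1)$. Insert $1=e_1+f_1$. By (8), the $e_1$ term is $\rho^N\mathbf 1\{\sigma=\sigma'\}$. The $f_1$ term is a sum of boundedly many blocks of $D_N$. So in the region of Proposition 1,
$$T(x\beta)T(\beta)=\rho(\beta)^N\big(1+O(\theta^N)\big)\quad\text{in operator norm}.\tag{10}$$
At $x=0$, $T(x\beta)$ means $T(1/\beta)^{\mathsf t}$. From now on $N$ is large.

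## 4. The winding operator and the spectral gap

By (10) we may define
$$\mathcal N(x)=\frac1{2\pi i}\oint_{|\beta|=1}T(\beta)^{-1}\partial_\beta T(\beta)\,d\beta .$$
For $x\in J$, take an orthonormal basis of common eigenvectors of the $T(\beta)$. On a vector with eigenvalue $\Lambda(\beta)$, the operator $\mathcal N$ acts as the winding number of $\Lambda$. So $\mathcal N$ is self-adjoint with integer spectrum.

By continuity, its multiplicities do not depend on $x$. By (7), $\mathcal N(0)=\mathcal N_0$. Hence $\mathcal N\geq0$, its kernel has dimension $|\mathcal G|$, and the eigenvalue $n$ has multiplicity at most $|\mathcal G|\binom Nn$.

**Proposition 2.** Fix $0<x<\zeta<1$ and put $\hat T=T(\zeta)/\kappa^N$. There is $\gamma>0$ such that
$$\big\|\hat T|_{\{\mathcal N=n\}}\big\|\le(1+C\theta^N)e^{-\gamma n}\ \text{ for all }n,\qquad \hat T^2=1+O(\theta^N)\ \text{ on }\ker\mathcal N .$$

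*Proof.* The function $\kappa(z)$ has a holomorphic logarithm on $x\le|z|\le1$. Comparing Laurent coefficients gives $\kappa(x/z)=\kappa(z)$, and $|\kappa|^2=\rho$ on $|z|=1$.

Each eigenvalue satisfies $\Lambda(x/\bar z)=\overline{\Lambda(z)}$. By (10), $|\Lambda/\kappa^N|=1+O(\theta^N)$ on both boundary circles. Also by (10), all zeros of $\Lambda$ in the annulus lie in $xe^{\delta}\le|z|\le e^{-\delta}$.

The winding numbers on the two circles are $n$ and $-n$, so there are $2n$ zeros $z_i$. With $G$ the Green function of this annulus,
$$\log|\Lambda(\zeta)/\kappa(\zeta)^N|=O(\theta^N)-\sum_{i=1}^{2n}G(\zeta,z_i).$$
The terms $G(\zeta,z_i)$ are bounded below, which gives the first claim.

If $n=0$, then $\log(\Lambda/\kappa^N)$ is holomorphic with real part $O(\theta^N)$. It is therefore constant up to $O(\theta^N)$ on compact sets. Since $\Lambda(\sqrt x)$ is real, $\Lambda(\zeta)/\kappa^N=\pm1+O(\theta^N)$. ∎

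## 5. Analytic continuation in the temperature

An operator on rows is *supported in an arc* $I$ if it changes only heights in the interior of $I$, with amplitudes depending only on the heights in $I$. Every operator is supported in the whole ring. An operator supported in $I$ extends by zero to $\bigotimes_{j\in I}\mathbb C^\Gamma$ with the same norm, so results on quantum spin systems apply.

Call a family $O=O_N(x)$ *local at $j$* if $O=\sum_{n\ge0}O_n$, where $O_n$ is supported in $[j-n,j+n]$, is holomorphic in a complex neighbourhood $\Omega$ of $J$, and satisfies $\|O_n\|\le Ce^{-cn}$ on $\Omega$. Here $\Omega$, $C$ and $c>0$ do not depend on $N$ or $j$.

Call a family *extensive* if it is a sum over $j$ of families local at $j$. If it is self-adjoint on $J$, its terms can be chosen self-adjoint there: replace $O_n(x)$ by $\frac12(O_n(x)+O_n(\bar x)^*)$.

**Lemma 3.** $\mathcal N$ is extensive.

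*Proof.* Let $\dot L_j$ be $L_j$ with its lower face differentiated in $\beta$. Then $T(x\beta)\partial_\beta T(\beta)$ is the sum of the $N$ translates of the operator with entries $\mathrm{tr}(L_N\cdots L_2\dot L_1)$. Inserting $1=e_k+f_k$ successively gives
$$L_N\cdots L_2=L_N\cdots L_2f_2+\sum_{k=3}^{N+1}(L_N\cdots L_kf_k)L_{k-1}R_{k-1}+R_{N+1},$$
where $R_k=e_kL_{k-1}e_{k-1}\cdots L_2e_2$. By (8),
$$R_k=\rho^{k-2}\,\frac{s_k^{\mathsf t}s_2}{s_ks_k^{\mathsf t}}\prod_{i=2}^k\mathbf 1\{\sigma_i=\sigma_i'\}.$$

So the $k$-th term gives an operator supported in the arc $[k-1,N+2]$. By Proposition 1, its norm is at most $C\theta^{N-k}|\rho|^N$. The first term has norm at most $C\theta^N|\rho|^N$. The last term is supported in $[1,2]$ and has norm at most $C|\rho|^N$.

Hence $\rho^{-N}T(x\beta)\partial_\beta T(\beta)$ is extensive, uniformly on $|\beta|=1$. By (10) it differs from $T^{-1}\partial_\beta T$ by $O(N\theta^N)$. This is an admissible term supported in the whole ring. ∎

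**Lemma 4.** Let $A$ be extensive and self-adjoint on $J$, and let $O$ be local at $j$. Then $e^{i\phi A}Oe^{-i\phi A}$ is local at $j$, uniformly in $0\le\phi\le2\pi$. So is $U^{-1}OU$, where $\partial_xU=-iAU$ and $U(0)=1$.

*Proof.* Take $\Omega$ bounded and convex. Let $O^{(n)}$ be the same expression formed using only the terms of $A$ and $O$ supported in $[j-n,j+n]$. It is supported in that arc and holomorphic on $\Omega$, with norm at most $Ce^{Cn}$.

For real $x$ we use the Lieb–Robinson bound [NSY, §3] in the following form. Evolve an operator for a bounded time under a self-adjoint, possibly time-dependent, exponentially decaying interaction. Deleting interaction terms that reach distance at least $d$ from its support changes the result by at most $Ce^{-cd}$ times its norm and the size of its support.

It follows that $\Delta_n=O^{(n)}-O^{(n-1)}$ has norm at most $Ce^{-cn}$ on $J$. Let $\omega$ be the harmonic measure of $J$ in $\Omega\setminus J$. Since $\log\|\Delta_n\|$ is subharmonic,
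$$\|\Delta_n(x)\|\le C\exp\big(-cn\,\omega(x)+Cn(1-\omega(x))\big).$$
As $\omega\to1$ at $J$, this is at most $Ce^{-cn/2}$ on a smaller neighbourhood of $J$, independent of $n$ and $N$. ∎

Define
$$K=\frac1{2\pi}\int_0^{2\pi}\phi\;e^{i\phi\mathcal N}(\partial_x\mathcal N)e^{-i\phi\mathcal N}\,d\phi,\qquad \partial_xU=-iKU,\qquad U(0)=1.$$
By Cauchy's estimate and Lemmas 3 and 4, $K$ is extensive. On $J$ it is self-adjoint, so $U$ is unitary there.

Decompose into the eigenspaces of $\mathcal N$. The diagonal blocks of $\partial_x\mathcal N$ vanish, because the eigenvalues are constant. For integers $m\ne n$,
$$\frac1{2\pi}\int_0^{2\pi}\phi\, e^{i\phi(m-n)}d\phi=\frac1{i(m-n)}.$$
Hence $\partial_x\mathcal N=-i[K,\mathcal N]$. We conclude that
$$\mathcal N=U\mathcal N_0U^{-1},\qquad\text{and $U^{-1}OU$ is local at $j$ whenever $O$ is.}\tag{11}$$

Regard $g\in\mathcal G$ as a row and put $\Psi_g=Ug$. These vectors form an orthonormal basis of $\ker\mathcal N$. Let $\Pi$ be the projection onto this kernel. Since $U$ commutes with $\tau$, we have $\tau\Psi_{(b,c)}=\Psi_{(c,b)}$.

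## 6. The corner transfer matrix formula as a formal series

### 6.1 Locality

Consider a finite bipartite complex of quadrilateral faces, with a marked even vertex $o$ and boundary heights fixed to $g$. Suppose the face weights lie in a ring of formal power series with maximal ideal $\mathfrak m$, with constant terms as in (W3). The law of $h_o$ then takes values in this ring.

A *track* is a maximal chain of faces joined across opposite edges. We use two kinds of complexes:

- those in which every track ends on the boundary, does not cross itself, and crosses any other track at most twice;
- cylinders $(\mathbb Z/N)\times[-N,N]$.

**Lemma 5.** For each $k$ there is $R$ such that, modulo $\mathfrak m^k$, the law of $h_o$ depends only on the weighted ball of radius $R$ about $o$. We assume that this ball avoids the boundary, and that $N\ge k$ for cylinders.

*Proof.* Join two vertices if they share a face. A *polymer* is a connected component of $\{h\ne g\}$ together with its heights. The weight of $h$ divided by the weight of $g$ is a product of polymer activities $z_\pi$.

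Suppose a track contains a face touching $\pi$. Follow it towards the boundary, up to the last consecutive face touching $\pi$. On the exit edge of that face $h=g$. If the face were flat, we would have $h=g$ on the whole face. So it is not flat.

Each face lies on two tracks. Hence, if $q$ tracks touch $\pi$, then $z_\pi\in\mathfrak m^{\lceil q/2\rceil}$, and $\pi$ touches at most $q^2$ faces. On a cylinder, a polymer touching all vertical tracks has $z_\pi\in\mathfrak m^N$. For any other polymer the argument applies to the horizontal tracks as well.

So modulo $\mathfrak m^k$ only polymers touching at most $4k^2$ faces matter. For $a\neq g_o$, the probability of $h_o=a$ is $\sum_\pi z_\pi\,\partial\log Z/\partial z_\pi$, summed over polymers with height $a$ at $o$. By the formal Mayer expansion, this is a sum over connected clusters of polymers containing $o$. Clusters of $k$ or more polymers contribute elements of $\mathfrak m^k$. ∎

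### 6.2 Cones

A *sector* with parameters $(\zeta_i,x_i)$ is an $m\times m$ square of faces carrying these parameters, with $o$ as its NW corner. Glue $n\ge2$ sectors cyclically along their sides at $o$. Fix $a\in\Gamma$. By Lemma 5, the probability that $h_o=a$ has a formal limit as $m\to\infty$:
$$Q_n(\zeta_1,x_1;\dots;\zeta_n,x_n)\in\mathbb R[[\zeta_1,x_1/\zeta_1,\dots,\zeta_n,x_n/\zeta_n]].$$
It is cyclically symmetric. We view it as a power series in the $x_i$ whose coefficients are Laurent series in the $\zeta_i$.

**Lemma 6.** For $n\geq2$,
$$Q_{n+1}(\alpha,x;\beta,x;\dots)=Q_n(\alpha\beta,x;\dots),$$
whatever the parameters of the other sectors.

*Proof.* For these two sectors, use power series in $\alpha$, $\beta$ and $x/(\alpha\beta)$. At the far end of their common side, attach an $m\times m$ rhombus with parameters $(\alpha\beta,x)$, so that the three pieces form a hexagon. Impose $g$ on the new boundary.

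For $m=1$ the hexagon is the left side of (5). In general, $m^3$ applications of (5) turn it into the other hexagon, with the same partition function for all boundary heights. In the new hexagon the rhombus $\alpha\beta$ is at $o$, and the other two rhombi are at distance $m$ from $o$.

The two complexes give the same law of $h_o$, and both satisfy the track condition. Within distance less than $m$ of $o$, they agree with the two cones in the statement. Apply Lemma 5. ∎

**Proposition 7.** With sums over paths as in (1), and $z=\zeta_1\cdots\zeta_n$,
$$Q_n(\zeta_1,x;\dots;\zeta_n,x)=\frac{\sum_{\sigma_0=a}z^{H(\sigma)}}{\sum_\sigma z^{H(\sigma)}}.$$

*Proof.* By Lemma 6, $Q_2(\alpha\beta,x;\gamma,x)=Q_2(\alpha,x;\beta\gamma,x)$. Comparing coefficients shows that, when all $x_i=x$, $Q_2$ is a series $Q(z,x)$ in $x$ and the product $z$. By Lemma 6 again, every $Q_n$ equals this same series.

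We claim that $Q$ does not depend on $x$. Put
$$\varphi(\alpha,\beta)=\partial_{x_1}Q_2(\alpha,x_1;\beta,x)\big|_{x_1=x}.$$
Differentiate $Q_2$ and $Q_3$ one sector at a time. In $Q_3$, merge the two sectors that are not being differentiated. This gives
$$\partial_xQ(\alpha\beta,x)=\varphi(\alpha,\beta)+\varphi(\beta,\alpha),$$
$$\partial_xQ(\alpha\beta\gamma,x)=\varphi(\alpha,\beta\gamma)+\varphi(\beta,\gamma\alpha)+\varphi(\gamma,\alpha\beta).$$
Let $d_k$ be the coefficient of $z^k$ in $\partial_xQ$, and let $\varphi_k$ be the coefficient of $\alpha^k\beta^k$ in $\varphi$. The two equations give $d_k=2\varphi_k$ and $d_k=3\varphi_k$. Hence $d_k=0$.

We may therefore set $x=0$. By (W2), a height then depends only on its distance $j$ from $o$. A configuration is a path $\sigma$, and a straight position $j$ is seen by $j$ faces of each sector. The weight of $\sigma$ is thus $z^{H(\sigma)}$. ∎

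Now take the box $[-m,m]^2$ with $\zeta=\xi=s$, so that $x=s^2$. Its SE and NW quadrants are sectors. By crossing, so are the other two, up to factors that telescope to a constant times $\sqrt{\psi_{h_o}}$ each. Apply Proposition 7 with $z=s^4=x^2$. It shows that the law of $h_o$ converges to $P_g$ as a formal series in $s$. By Lemma 5, the same holds on the cylinders as $N\to\infty$.

## 7. The height distribution at all temperatures

Let $\chi$ be multiplication by $\mathbf 1\{\sigma_0=a\}$.

**Proposition 8.** For every $x\in J$, $\ \langle\Psi_g,\chi\Psi_g\rangle\to P_g(a)$ as $N\to\infty$.

*Proof.* By (11), the functions $u_N(x)=\langle g,U^{-1}\chi Ug\rangle$ are holomorphic and uniformly bounded in a fixed neighbourhood of $J$. The function $P_g(a)$ is holomorphic near $J$, since the sums in (1) are dominated by $\prod_j(1+|x|^{2j})$. By Vitali's theorem, it suffices to show that the Taylor coefficients of $u_N$ at $0$ converge to those of $P_g(a)$.

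Fix $N$. In the rest of this proof, $O(\cdot)$ denotes order of vanishing at $0$.

Let $\mathcal A$ be the algebra of matrices holomorphic near $x=0$ whose $(\sigma,\sigma')$ entry is $O(x^{d(\sigma,\sigma')})$, where $d$ is Hamming distance. It is closed under inverses, exponentials, integration over parameters, and $x\partial_x$. By (W2), $\tau^{-1}T(\beta)\in\mathcal A$. Hence $\mathcal N\in\mathcal A$ and $xK\in\mathcal A$, and the Dyson series gives $U\in\mathcal A$.

Distinct ground rows are at distance at least $N/2$. So, with $x=s^2$,
$$\Psi_g(g)=1+O(s),\qquad\Psi_g(g')=O(s^N)\quad\text{for }g'\in\mathcal G\setminus\{g\}.\tag{12}$$

Take $\zeta=s$, so that $T$ is symmetric, and put $v=T^Ng$. By (W3), $T(1-\Pi)=O(s)$. Since $T$ commutes with $\Pi$, we get $(1-\Pi)v=O(s^N)$.

Also $v(g)=1+O(s)$. For any other ground row $g'$ we have $v(g')=O(s^N)$, because every column between $g$ and $g'$ contains a non-flat face. Comparing with (12) gives
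$$v=(1+O(s))\Psi_g+O(s^N),$$
with a scalar prefactor. Therefore
$$u_N(s^2)=\frac{\langle v,\chi v\rangle}{\langle v,v\rangle}+O(s^N).$$
The ratio is the probability that $h_o=a$ on the cylinder. By Section 6 it converges coefficientwise to $P_g(a)$. ∎

## 8. Gibbs measures: proof of the theorem

Fix $x$, $y$ and $\zeta$. By Proposition 2 and the multiplicity bound,
$$\hat T^M-\Pi\to0\ \text{ in trace norm, for even }M\in[N/8,3N].\tag{13}$$
Taking the trace with $M=N$ proves **(a)**.

### 8.1 The phases

Operators supported in disjoint arcs are uncorrelated in the basis vector $g$. So by (11), heights have uniformly exponentially decaying covariances under $|\Psi_g(\sigma)|^2$.

By Proposition 8 and Chebyshev's inequality, the empirical height distributions on even and odd sites concentrate at $(P_{(b,c)},P_{(c,b)})$. By (4), there are therefore disjoint sets of rows $A_g$ with
$$\|\mathbf 1_{A_g}\Psi_g-\Psi_g\|\to0.\tag{14}$$

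Let $O$ be a local function of $h$. Choose a slab of height $k$, between two even rows, that contains its support. Let $\hat T_O$ be $\hat T^k$ with $O$ inserted in the sum over heights. Entrywise, $|\hat T_O|\le\|O\|_\infty\hat T^k$. Hence $\|\hat T_O\|\le(1+o(1))\|O\|_\infty$.

For $g\ne g'$, (13) and (14) give
$$|\langle\Psi_{g'},\hat T_O\Psi_g\rangle|\le\|O\|_\infty\,\big\|\mathbf 1_{A_{g'}}\hat T^{N+k}\mathbf 1_{A_g}\big\|+o(1)\to0.\tag{15}$$

Choose a subsequence $\mathcal S$ of the factorials along which
$$\mu_g(O):=\lim_N\langle\Psi_g,\hat T_O\Psi_g\rangle$$
exists for all $O$ and $g$. By (13) and (14), $\mu_g$ is the limit of the torus measure conditioned on row $N/2$ lying in $A_g$. So it is a Gibbs measure. It is $2\mathbb Z^2$-invariant by construction. Its one-point laws are given by Proposition 8, so the $\mu_g$ are distinct.

Suppose the slabs of $O$ and $O'$ are separated by an even number $d$ of rows. Then $\hat T_{OO'}=\hat T_{O'}\hat T^d\hat T_O$, and $\|\hat T^d-\Pi\|\le e^{-\gamma d}+o(1)$. With (15) this gives
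$$|\mu_g(OO')-\mu_g(O)\mu_g(O')|\le\|O\|_\infty\|O'\|_\infty\,e^{-\gamma d}.$$
In particular each $\mu_g$ is ergodic.

Along $\mathcal S$, the torus measure converges to the average of the $\mu_g$. By uniqueness of the ergodic decomposition, every lattice symmetry of the model permutes the $\mu_g$. Exchange of the two coordinates is such a symmetry, so correlations also decay horizontally. This proves **(b)**.

### 8.2 A variational inequality

Let $\nu$ be a Gibbs measure invariant under $L\mathbb Z^2$, with $L$ even. Let $\Phi$ be a sum of distinct translates of a fixed local function in an $N\times N$ box. Writing $\mathbb E_N$ for the torus expectation, we have
$$\nu(\Phi)\le\log\nu(e^\Phi)\le\log\mathbb E_N(e^\Phi)+O(N).\tag{16}$$

The first inequality is Jensen's. For the second, condition on the heights outside the box. Two height functions of the same parity can be glued across a layer of bounded width. So, with or without $e^\Phi$, the resulting partition function is within a factor $e^{O(N)}$ of the one on the torus.

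### 8.3 Rows of periodic Gibbs measures

Let $f$ be a real local function of row $0$. Put $m=\max_g\mu_g(f)$, and let $F$ be the sum of the $N/L$ translates of $f$ by multiples of $L$. By the separation theorem, it suffices to prove $\nu(f)\le m$.

Fix $\varepsilon>0$. We claim that for large $N\in\mathcal S$,
$$F\le(m+\varepsilon)N/L+C_\varepsilon\,\mathcal N\tag{17}$$
as operators.

Indeed, by (11), $U^{-1}fU$ is within $\varepsilon/4$ of a self-adjoint operator $B$ supported in an arc whose length does not depend on $N$. Let $P$ project onto the rows with no straight position in that arc. On the range of $P$, the operator $PBP$ is diagonal, with entries $\langle g,Bg\rangle\le m+\varepsilon/2$. By Cauchy–Schwarz,
$$B\le m+3\varepsilon/4+C_\varepsilon(1-P).$$
The translates of $1-P$ sum to at most $C_\varepsilon\mathcal N_0$. Conjugating by $U$ gives (17).

By Lemma 3, for small $s\geq0$,
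$$\|e^{sF}\mathcal Ne^{-sF}-\mathcal N\|\le N\sum_nCe^{-cn}\big(e^{Cs(n+1)}-1\big)\le C'sN.$$

Let $v$ be a unit vector with $\mathcal Nv=nv$, and put $v_s=e^{sF}v/\|e^{sF}v\|$. This is an eigenvector of $e^{sF}\mathcal Ne^{-sF}$ with eigenvalue $n$. Hence $\langle v_s,\mathcal Nv_s\rangle\le n+C'sN$. By (17),
$$\partial_s\log\|e^{sF}v\|=\langle v_s,Fv_s\rangle\le(m+\varepsilon)N/L+C_\varepsilon(n+C'sN).$$

Fix a small $s>0$ with $C_\varepsilon C's\le\varepsilon/L$. Integrate the last bound and sum over an eigenbasis, using Proposition 2. For fixed $M$ and large $N\in\mathcal S$ we get
$$\|e^{sF}\hat T^M\|\le C\,e^{s(m+2\varepsilon)N/L}\big(1+e^{sC_\varepsilon-\gamma M}\big)^N.$$

Take $M$ to be a multiple of $L$, and apply (16) with $sF$ inserted on every $M$-th row. Bound the trace by the dimension times the norm, and let $N\to\infty$. This gives
$$s\,\nu(f)\le s(m+2\varepsilon)+L\log\big(1+e^{sC_\varepsilon-\gamma M}\big).$$
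Let $M\to\infty$ and then $\varepsilon\to0$. This proves the first part of **(c)**.

### 8.4 The isotropic case

Let $\zeta=\xi$, so that the model is invariant under reflection in a column. Let $f$ be any real local function. Choose a large period $L$ of $\nu$ with $2L\in\mathcal S$, and let $N$ be a multiple of $2L$.

Let $\Phi$ be the sum of the translates of $f/2$ over $L\mathbb Z^2$. Let $W$ be the normalized left-to-right transfer matrix of a vertical slab of width $L$, centred on one column of insertions. By (a),
$$\mathbb E_N(e^\Phi)\le\mathrm{Tr}\,W^{N/L}\le(\mathrm{Tr}\,WW^{\mathsf t})^{N/2L}.$$

The last trace is the normalized partition function of a $2L\times N$ torus with $e^{(f+f')/2}$ inserted every $L$ rows. Here $f'$ is the mirror image of $f$. Bound each insertion by $O=(e^f+e^{f'})/2$.

Now compute this trace in the other direction, using rows of length $2L$ and slabs of height $L$ centred on the insertions. It is at most $C_L\|\hat T_O\|^{N/L}$. So (16) gives
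$$\nu(f)\le\log\|\hat T_O\|.$$

Let $L\to\infty$. By (13), (15), and the fact that reflections permute the $\mu_g$,
$$\nu(f)\le\log\max_g\mu_g(e^f).$$
Replace $f$ by $\varepsilon f$ and let $\varepsilon\downarrow0$. Then $\nu(f)\le\max_g\mu_g(f)$ for every local $f$. Hence $\nu$ lies in the convex hull of the $\mu_g$. This completes **(c)**.

### 8.5 Boundary conditions

In the RSOS model, $\rho$ has no zero on $(x,1]$. By (6) and continuity, $X_j(\zeta)$ is positive definite on this interval. Hence
$$w_\zeta(a,a;a+1,a+1)\,w_\zeta(a,a;a-1,a-1)>w_\zeta(a,a;a+1,a-1)^2.$$
By crossing, the same holds for the other diagonal. These inequalities are the FKG lattice condition on the distributive lattice of height functions of a given parity.

The ground state $(1,2)$ is the least element of its lattice. By the usual monotonicity argument, the box measures with this boundary condition converge to a periodic Gibbs measure $\mu_{\min}$. It is stochastically smallest among the Gibbs measures of its parity, so $\mu_{\min}\le\mu_{(1,2)}$.

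On the other hand, by (c) and the monotonicity of (3) in $\ell$, every one-point law of $\mu_{\min}$ dominates that of $\mu_{(1,2)}$. Stochastically ordered measures with equal one-point laws coincide, so $\mu_{\min}=\mu_{(1,2)}$. The other three extreme ground states are treated in the same way. This proves **(d)**. ∎
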